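\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rem}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{theo}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lem}[defin]{Lemma}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\F{{\mathbf F}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\Gal{\operatorname{Gal}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Lie{\operatorname{Lie}}
\def\Sel{\operatorname{Sel}}
\def\Sha{\operatorname{Sha}}
\def\Fr{\operatorname{Fr}}

\title{On potential violations of the Hasse principle for curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

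\begin{abstract}
Clark conjectured that a curve of positive genus over a number field which has no rational point is a counterexample to the Hasse principle over some finite extension. We prove this, and its analogue for every projective variety with an unramified morphism to a torsor under an abelian variety. We first construct, for any abelian variety and any prime $\ell$, twists of rank zero by characters of large $\ell$-power order that are trivial at given places. We then use these characters to remove the local obstructions without creating a rational point.
\end{abstract}

\section{Introduction}

By the Hasse--Minkowski theorem, a curve of genus $0$ over a number field has a rational point as soon as it has a point over every completion. This fails in positive genus. Moreover, a curve which lacks rational points for a local reason may violate the Hasse principle once the base field is enlarged. This led Clark \cite{Cl} to the following notion.

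\begin{defin}
Let $X$ be a geometrically integral variety over a number field $K$. We say that $X$ is \emph{locally soluble} over a finite extension $L/K$ if $X(L_w)\neq\emptyset$ for every place $w$ of $L$. We say that $X$ is a \emph{potential Hasse principle violation} if it is locally soluble over some finite extension $L/K$ with $X(L)=\emptyset$.
\end{defin}

Curves will be smooth, projective and geometrically integral. Conjecture 4 of \cite{Cl} states that every curve of positive genus without rational points is a potential Hasse principle violation. We prove it in a more general form.

\begin{theo}\label{main}
Let $X$ be a projective geometrically integral variety over a number field $K$ which admits an unramified morphism to a torsor under an abelian variety. If $X(K)=\emptyset$, then $X$ is a potential Hasse principle violation.

More precisely, let $S_0$ be a finite set of places at which $X$ has local points. There is a finite extension $L/K$, obtained by successive cyclic extensions and totally split at $S_0$, such that $X$ is locally soluble over $L$ and $X(L)=\emptyset$.
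\end{theo}

The hypothesis holds for closed subvarieties of torsors. Through the Albanese morphism, it also holds for smooth projective varieties whose cotangent bundle is globally generated.

\begin{cor}\label{maincor}
Let $K$ be a number field.
\begin{itemize}
\item[$(i)$] A curve over $K$ satisfies the Hasse principle over every finite extension of $K$ if and only if it has genus $0$ or has a $K$-rational point.
\item[$(ii)$] A curve of positive genus which is not locally soluble over $K$ violates the Hasse principle over infinitely many pairwise linearly disjoint extensions of $K$.
\item[$(iii)$] For an abelian variety $A/K$, every nonzero class of $H^1(K,A)$ restricts to a nonzero element of the Tate--Shafarevich group $\Sha(A/L)$ for some finite extension $L/K$.
\end{itemize}
\end{cor}

Violations of this kind were found on Shimura curves by Jordan \cite{Jo} and by Skorobogatov and Yafaev \cite{SY}. Clark proved his conjecture for curves of gonality greater than $2m$, where $m>1$ is a common multiple of the least degrees of the local points (\cite{Cl}, Theorem 6). Such curves have only finitely many points of degree dividing $m$, so one can prescribe the completions of $L$ and still avoid all these points. This covers all but finitely many Shimura curves of squarefree level over $\Q$ attached to division algebras; Corollary \ref{maincor} covers all those of positive genus.

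Recently Barcau and \c{T}urca\c{s} \cite{BT} showed that a curve of genus at least $2$ gains no point in almost all quadratic extensions with prescribed completions. This gives the conjecture in genus at least $2$ when quadratic extensions suffice to remove the local obstructions. For a torsor one can also use an extension of degree less than the index, when the local obstructions allow it; see \cite{Cr}. In these cases one has information on $[L:K]$, for which our method gives no bound.

In general the degrees needed to reach local solubility are imposed by the curve, and the curve may have infinitely many points of those degrees. Mazur and Rubin \cite{MR} construct cyclic extensions of $\ell$-power degree in which a curve gains no point. They assume that all endomorphisms of the Jacobian are defined over $K$, and $\ell$ must lie in a certain set of primes of positive density. We need every prime, including $2$, and arbitrary local behaviour, but we only need to control the top layer of the extension. We say that a character $\theta\colon \Gal(\overline K/K)\to\C^\times$ of finite order \emph{occurs in} an abelian variety $A/K$ if the $\theta$-eigenspace of $A(\overline K)\otimes\C$ is nonzero.

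\begin{theo}\label{twist}
Let $A$ be an abelian variety over a number field $K$, let $\ell$ be a prime, $S$ a finite set of places, $\psi$ a character of finite order and $j_0$ an integer. There is a character $\theta$ of order $\ell^j$ with $j\geq j_0$ such that $\psi\theta$ does not occur in $A$ and $\theta$ is trivial on the decomposition groups at $S$. One can take $\theta$ ramified at exactly two places, of distinct residue characteristics.
\end{theo}

No finiteness of Tate--Shafarevich groups is assumed in any of these results.

The proof has three steps. In Section \ref{secheight} we twist $A$ by a character of order $\ell^2$, so that an element of inertia acts on the Tate module by a central operator without eigenvalue $\pm1$. We then use commutators to find a Galois element at which a height pairing on the Selmer group is nondegenerate. The pairing is the one of Mazur and Tate \cite{MT} at a tame prime, written with cochains in the manner of Nekov\'a\v{r} \cite{Ne}; we define it directly and do not use this identification. The independence argument is that of Kummer theory on abelian varieties \cite{Ri}, and such commutators also appear in the study of the Galois groups of $1$-motives \cite{Be}.

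In Section \ref{secrank} we approximate this element by the Frobenius of a prime $\fq$, which plays a role similar to the silent primes of \cite{MR}. We show that the rank grows in only a bounded number of layers of a long cyclic extension ramified at $\fq$. This is a finite-level version of the relation between nondegenerate heights and semisimplicity of Iwasawa modules due to Schneider \cite{Sc} and Perrin-Riou \cite{PR}. Tame primes are used in place of a $\Z_\ell$-extension, on the side of $L$-values, by Kriz and Nordentoft \cite{KN}.

In Section \ref{secHP} we arrange for the last local obstruction to disappear in the top layer of a cyclic extension. The lower layers have no point because the obstruction is still present, and the top layer adds none because the rank does not grow.

\section{A height pairing at a tame prime}\label{secheight}

\subsection{Tame characters and an auxiliary twist}

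We write $G_K$ for the absolute Galois group of $K$, and $D_v\supset I_v$ for a decomposition group and its inertia group at a place $v$. For a finite set $S$ of places containing the archimedean ones, $\cO_S$ is the ring of $S$-integers and $G_S$ is the Galois group of the maximal extension unramified outside $S$. Cochains are continuous and inhomogeneous, and cochains on $G_S$ are also viewed as cochains on $G_K$.

\begin{lem}\label{tame}
Assume that $\cO_S$ is principal. Let $n\geq2$, and let $\fq\notin S$ be a place prime to $n$ which splits completely in the field generated by all $n$-th roots of elements of $\cO_S^\times$. There is a surjective character $\chi\colon G_K\to\Z/n\Z$ which is trivial on $D_v$ for $v\in S$, unramified outside $\fq$ and totally ramified at $\fq$.
\end{lem}

\begin{proof}
Let $k$ be the residue field at $\fq$. It contains the $n$-th roots of unity, and every $S$-unit is an $n$-th power in $k$. So there is a surjection $k^\times\to\Z/n\Z$, and it kills $\cO_S^\times$. As $\cO_S$ is principal, the id\`ele class group is the quotient of $\prod_{v\in S}K_v^\times\times\prod_{v\notin S}\cO_v^\times$ by $\cO_S^\times$. We project this product onto $k^\times$ and apply class field theory.
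\end{proof}

Until the end of Section \ref{secrank} we fix an abelian variety $A/K$, a prime $\ell$ and a finite set $S$ with $\cO_S$ principal. We assume that $S$ contains the archimedean places, the places above $\ell$ and the places of bad reduction of $A$.

Let $\zeta\in\C$ be a primitive $\ell^2$-th root of unity. By Lemma \ref{tame} there are a place $\fp\notin S$ and a surjective character $\eta\colon G_K\to\langle\zeta\rangle$, trivial at $S$, unramified outside $\fp$ and totally ramified at $\fp$. Let $B$ be the twist of $A^{\ell(\ell-1)}$ given by
$$B(\overline K)=A(\overline K)\otimes_\Z\Z[\zeta],\qquad g(P\otimes x)=gP\otimes\eta(g)^{-1}x .$$
It has good reduction outside $\Sigma=S\cup\{\fp\}$. We put $b=\dim B$, and we denote by $B'$ the dual abelian variety, by $T$ and $T'$ the $\ell$-adic Tate modules of $B$ and $B'$, and by $\langle\ ,\ \rangle\colon T'\times T\to\Z_\ell(1)$ the Weil pairing.

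Choose $\iota\in I_\fp$ with $\eta(\iota)=\zeta^{-1}$. It acts trivially on $\Z_\ell(1)$, and on $T$ as the $K$-automorphism $\zeta$ of $B$. Since $\zeta-1$ divides $\ell$ in $\Z[\zeta]$, we have the following two properties.
\begin{itemize}
\item[(A)] On $T$ and $T'$ the action of $\iota$ commutes with that of $G_K$, and its eigenvalues are different from $\pm1$.
\item[(B)] The points of $B[\ell^\infty]$ and $B'[\ell^\infty]$ fixed by $\iota$ are killed by $\ell$.
\end{itemize}

\subsection{Selmer groups}

Let $\cS=\varprojlim\Sel_{\ell^m}(B/K)\subset H^1(G_\Sigma,T)$, and define $\cS'$ in the same way for $B'$. These are finitely generated $\Z_\ell$-modules. By Tate's local duality, the Kummer images of $B(K_v)$ and $B'(K_v)$ are exact annihilators of each other at every place (\cite{Mi}, I.3 and I.6).

By Faltings \cite{Fa}, the representation $T\otimes\Q_\ell$ is semisimple and its commutant is $\End_K(B)\otimes\Q_\ell$. For a large enough finite extension $E/\Q_\ell$ we can therefore write
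$$T\otimes E=\bigoplus_\nu U_\nu,\qquad T'\otimes E=\bigoplus_\nu U'_\nu,\qquad U'_\nu=U_\nu^*(1),$$
where the $U_\nu$ are absolutely irreducible and are cut out by idempotents $e_\nu\in\End_K(B)\otimes E$. The Weil pairing between $U'_\mu$ and $U_\nu$ is zero for $\mu\neq\nu$. Accordingly $\cS\otimes E=\bigoplus\cS_\nu$ and $\cS'\otimes E=\bigoplus\cS'_\nu$.

\begin{lem}\label{balance}
For every $\nu$ we have $\dim_E\cS_\nu=\dim_E\cS'_\nu$.
\end{lem}

\begin{proof}
Let $\mathcal L_v\subset H^1(K_v,U_\nu)$ be the local condition defining $\cS_\nu$. Poitou--Tate duality (\cite{FP}, II.2.2.2; see also \cite{NSW}, 8.7.9) gives
$$\dim\cS_\nu-\dim\cS'_\nu=\dim U_\nu^{G_K}-\dim (U'_\nu)^{G_K}+\sum_{v\in\Sigma}\big(\dim\mathcal L_v-\dim U_\nu^{D_v}\big).$$
An abelian variety over a nonarchimedean completion has finite torsion, so the invariants under $G_K$, and under $D_v$ for $v$ finite, vanish. We have $\mathcal L_v=0$ for $v\nmid\ell$. The logarithm identifies $\bigoplus_{v\mid\ell}\mathcal L_v$ with $e_\nu(\Lie B\otimes_\Q E)$. Finally $\bigoplus_{v\mid\infty}U_\nu^{D_v}\simeq e_\nu(W\otimes_\Q E)$, where
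$$W=\bigoplus_{v\mid\infty}H_1(B(\overline K_v),\Q)^{D_v}.$$
So the right hand side is the difference of the traces of $e_\nu$ on $\Lie B\otimes_\Q E$ and on $W\otimes_\Q E$. Complex uniformization gives an isomorphism of $\End_K(B)$-modules
$$W\otimes_\Q\R\simeq\bigoplus_{v\mid\infty}(\Lie B\otimes_K\overline K_v)^{D_v}=\Lie B\otimes_\Q\R.$$
Every $K$-endomorphism of $B$ thus has the same trace on the $\Q$-vector spaces $W$ and $\Lie B$. We conclude by linearity.
\end{proof}

In particular $\cS$ and $\cS'$ have the same rank, which we call $r$.

\begin{lem}\label{cochains}
There are cocycles $c_i\colon G_\Sigma\to T$ and $c'_k\colon G_\Sigma\to T'$, and cochains $z_{ik}\colon G_\Sigma\to\Z_\ell(1)$, for $1\leq i,k\leq r$, with the following properties.
\begin{itemize}
\item[$(i)$] The classes of the $c_i$ and of the $c'_k$ generate submodules of finite index of $\cS$ and $\cS'$.
\item[$(ii)$] The $c_i$ and the $c'_k$ vanish on $D_\fp$.
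\item[$(iii)$] We have $dz_{ik}=c'_k\cup c_i$, and $z_{ik}$ vanishes on $I_\fp$.
\end{itemize}
\end{lem}

\begin{proof}
Start with cocycles satisfying $(i)$. The groups $H^1(K_\fp,T)$ and $H^1(K_\fp,T')$ are finite since $\fp\nmid\ell$. So we obtain $(ii)$ after multiplying by a power of $\ell$ and subtracting coboundaries.

As $\cO_\Sigma$ is principal, $H^2(G_\Sigma,\mu_{\ell^m})$ is the $\ell^m$-torsion of the Brauer group of $\cO_\Sigma$, which injects into the sum of the local Brauer groups (\cite{NSW}, 8.3.11). The class of $c'_k\cup c_i$ is locally trivial by local duality. It is therefore zero in $H^2(G_\Sigma,\Z_\ell(1))=\varprojlim H^2(G_\Sigma,\mu_{\ell^m})$, and we can write $c'_k\cup c_i=dz_{ik}$.

By $(ii)$ the restriction of $z_{ik}$ to $D_\fp$ is a cocycle, with a class in $\varprojlim K_\fp^\times/K_\fp^{\times\ell^m}$. Let $\pi$ generate the ideal $\fp\cO_S$. After subtracting from $z_{ik}$ a $\Z_\ell$-multiple of the Kummer cocycle of $\pi$, this class has valuation zero, so it is unramified. As $I_\fp$ acts trivially on $\Z_\ell(1)$, the cochain $z_{ik}$ then vanishes on $I_\fp$.
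\end{proof}

\subsection{Choice of a Frobenius element}

We fix these cochains and a generator of $\Z_\ell(1)$. For $g\in G_\Sigma$ we get a matrix $Z(g)=(z_{ik}(g))$ of size $r$ over $\Z_\ell$. Its determinant is understood to be $1$ if $r=0$.

\begin{prop}\label{sigma}
There is an element $\sigma\in G_\Sigma$ such that
\begin{itemize}
\item[$(i)$] $\sigma$ acts on $T$ and $T'$ as $\iota$ does, and fixes all $\ell$-power roots of elements of $\cO_S^\times$;
\item[$(ii)$] $c_i(\sigma)=0$ and $c'_k(\sigma)=0$ for all $i$ and $k$;
\item[$(iii)$] $\det Z(\sigma)\neq0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $H$ be the kernel of the action of $G_\Sigma$ on $T\oplus T'\oplus\Z_\ell(1)$. A class $c$ in $\cS\otimes E$ or $\cS'\otimes E$ restricts to a homomorphism on $H$, which satisfies $c(g\alpha g^{-1})=g\,c(\alpha)$. By (A), the element $\iota$ is central in $G_\Sigma/H$ and $\iota-1$ is invertible on $T\otimes E$ and $T'\otimes E$. So $G_\Sigma/H$ has no cohomology with values in these modules, and $c$ is determined by its restriction to $H$.

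The equation $dz_{ik}=c'_k\cup c_i$ reads
$$z_{ik}(gh)=z_{ik}(g)+g\,z_{ik}(h)-\langle c'_k(g),g\,c_i(h)\rangle .$$
The cocycles $c_i$ and $c'_k$ vanish on the commutator subgroup $[H,H]$, so
\begin{equation}\label{additive}
Z(\gamma h)=Z(\gamma)+Z(h)\qquad\text{for }\gamma\in[H,H]\text{ and }h\in G_\Sigma .
\end{equation}
Apply this to $\alpha\beta=[\alpha,\beta]\,\beta\alpha$ with $\alpha,\beta\in H$. We find that $Z([\alpha,\beta])$ is the matrix of the bilinear form
$$h_{\alpha,\beta}(c,c')=\langle c'(\beta),c(\alpha)\rangle-\langle c'(\alpha),c(\beta)\rangle$$
on $(\cS\otimes E)\times(\cS'\otimes E)$. Let $\mathcal H$ be the $E$-span of these forms. Its elements are block diagonal, with blocks $\cS_\nu\times\cS'_\nu$.

We claim that for each $\nu$ every bilinear form on $\cS_\nu\times\cS'_\nu$ is the restriction of an element of $\mathcal H$. By Schur's lemma $\iota$ acts on $U_\nu$ by a scalar $\xi$, and it acts on $U'_\nu$ by $\xi^{-1}$. On this block we thus have
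$$h_{\alpha,\iota\beta\iota^{-1}}(c,c')=\xi^{-1}\langle c'(\beta),c(\alpha)\rangle-\xi\,\langle c'(\alpha),c(\beta)\rangle .$$
As $\xi\neq\xi^{-1}$ by (A), the restriction of $\mathcal H$ contains all the forms $\langle c'(\beta),c(\alpha)\rangle$. Now the maps $c\mapsto c(\alpha)$ for $\alpha\in H$ span a $G_K$-stable subspace of $\Hom_E(\cS_\nu,U_\nu)$. Since $U_\nu$ is absolutely irreducible, this subspace is $\Hom_E(\cS_\nu/N,U_\nu)$ for some subspace $N$ of $\cS_\nu$. The classes in $N$ vanish on $H$, so $N=0$. In the same way the maps $c'\mapsto c'(\beta)$ span $\Hom_E(\cS'_\nu,U'_\nu)$. The restriction of $\mathcal H$ therefore contains all forms of rank one, which proves the claim.

By the claim and Lemma \ref{balance}, the determinant of each block is a nonzero polynomial function on $\mathcal H$. So is the product of these determinants. The integral combinations of the $h_{\alpha,\beta}$ are Zariski dense in $\mathcal H$, so one of them is nondegenerate. By (\ref{additive}) its matrix is $Z(\gamma)$ for some $\gamma\in[H,H]$.

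We put $\sigma=\gamma\iota$. As $c_i$, $c'_k$ and $z_{ik}$ vanish at $\iota$, we get $(ii)$ and $Z(\sigma)=Z(\gamma)$, hence $(iii)$. The $\ell$-power roots of $S$-units generate an abelian extension of $K(\mu_{\ell^\infty})$, so they are fixed by $\gamma$. They are fixed by $\iota$ because this extension is unramified at $\fp$. This gives $(i)$.
\end{proof}

\section{Ranks in cyclic extensions}\label{secrank}

We fix $\sigma$ as in Proposition \ref{sigma}. Let $N\geq1$ and $n=\ell^N$. By Chebotarev's theorem we can choose a place $\fq\notin\Sigma$, whose residue characteristic differs from that of $\fp$, and a Frobenius element $\Fr\in D_\fq$ whose image in $G_\Sigma$ is as close to $\sigma$ as we wish. We require that
\begin{itemize}
\item $\Fr$ acts as $\sigma$ on $B[n]$, on $B'[n]$ and on the $n$-th roots of $S$-units;
\item the $c_i$, $c'_k$ and $z_{ik}$ take the same values modulo $n$ at $\Fr$ and at $\sigma$.
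\end{itemize}
Lemma \ref{tame} then gives a character $\chi\colon G_K\to\Z/n\Z$, trivial at $S$, unramified outside $\fq$ and totally ramified at $\fq$. Let $F/K$ be the corresponding cyclic extension and $\Gamma$ its Galois group. Let $s$ be the generator of $\Gamma$ with $\chi(s)=1$, and put $t=s-1$ and $\Sigma'=\Sigma\cup\{\fq\}$.

In this section a \emph{constant} is a nonnegative integer independent of $N$, $\fq$ and $\chi$.

\subsection{The reciprocity law}

\begin{lem}\label{recip}
There is a constant $a_0$ with the following property. Let $u,u_1\colon G_{\Sigma'}\to B[n]$ be cochains such that
$$du=0,\qquad du_1=-u\cup\chi .$$
Assume that for $v\in S$ the cocycles $u|_{D_v}$ and $u_1|_{D_v}$ have their classes in the Kummer image of $B(K_v)$. Then $\ell^{a_0}$ kills the class of $u$ in $H^1(K,B[n])$.
\end{lem}

\begin{proof}
For $v=\fp$ and $v=\fq$, some element of $D_v$ acts on $B[n]$ and $B'[n]$ as $\iota$. By (B), local duality and the local Euler characteristic formula,
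$$|H^1(K_v,B[n])|=|B(K_v)[n]|\cdot|B'(K_v)[n]|\leq\ell^{4b}.$$
Hence the class of $\ell^{4b}u$ lies in $\Sel_n(B/K)$. The cokernel of $\cS\to\Sel_n(B/K)$ embeds in the quotient of $\Sha(B/K)[\ell^\infty]$ by its maximal divisible subgroup, which is a finite group. Together with Lemma \ref{cochains} $(i)$, this gives a constant $e$ such that
$$\ell^eu=\sum_ix_ic_i+dm\qquad\text{for some }x_i\in\Z/n\Z\text{ and }m\in B[n].$$
We replace $(u,u_1)$ by $(\ell^eu-dm,\ \ell^eu_1+m\cup\chi)$. The hypotheses still hold because $\chi$ vanishes on $D_v$ for $v\in S$, and now $u=\sum x_ic_i$.

Fix $k$, put $z=\sum_ix_iz_{ik}$ and consider the $2$-cochain
$$w=c'_k\cup u_1-z\cup\chi$$
on $G_{\Sigma'}$, with values in $\mu_n$. Both $c'_k\cup u_1$ and $z\cup\chi$ have differential $c'_k\cup u\cup\chi$, so $w$ is a cocycle. We compute its local invariants.
\begin{itemize}
\item For $v\notin\Sigma'$ the class of $w$ is unramified, so its invariant is zero.
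\item For $v\in S$ we have $w=c'_k\cup u_1$ on $D_v$. The invariant is zero because the two Kummer images are orthogonal.
\item On $D_\fp$ we have $c'_k=0$, so $w=-z\cup\chi$. This is the cup product of two unramified cocycles, and its invariant is zero.
\end{itemize}
By the reciprocity law the invariant at $\fq$ is zero as well.

The cochains $c'_k$ and $z$ are unramified at $\fq$, and $c'_k(\Fr)\equiv0 \pmod n$. So $c'_k$ vanishes modulo $n$ on $D_\fq$. It follows that $z|_{D_\fq}$ is the Kummer cocycle of a unit $\epsilon$ of $K_\fq$, and that $w=-z\cup\chi$ on $D_\fq$. The vanishing of the invariant means that $\epsilon$ is a norm from the completion of $F$ at $\fq$. This extension is totally and tamely ramified of degree $n$, so $\epsilon$ is an $n$-th power and $z(\Fr)=0$. We have shown that
$$\sum_ix_i\,z_{ik}(\sigma)\equiv0\pmod n\qquad\text{for all }k.$$
Therefore $\det Z(\sigma)$ kills every $x_i$, and we can take $a_0=e+v_\ell(\det Z(\sigma))$.
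\end{proof}

\subsection{The Mordell--Weil lattice}

Let $\Omega=B(F)/B(F)_{\mathrm{tors}}$.

\begin{prop}\label{lattice}
There are constants $a$ and $d\geq1$ such that
\begin{itemize}
\item[$(i)$] if $P\in\Omega$ and $t^2P\in n\Omega$, then $\ell^a\,tP\in n\Omega$;
\item[$(ii)$] $\dim_{\F_\ell}(\Omega/\ell\Omega)^\Gamma\leq d$.
\end{itemize}
\end{prop}

\begin{proof}
As $F/K$ is unramified at $\fp$, the element $\iota$ fixes $F$. By (B) the group $B(F)[\ell^\infty]$ is killed by $\ell$. In particular $\ell\,B(F)_{\mathrm{tors}}\subset nB(F)$. For $(i)$ it is thus enough to show that if $P\in B(F)$ satisfies $t^2P\in nB(F)$, then $\ell^{a_0+1}tP\in nB(F)$. We can then take $a=a_0+2$.

Let $D=B(F)+B[n]$. This is the group of points $Q\in B(\overline K)$ with $nQ\in nB(F)$. Since $\ell$ kills $B(F)\cap B[n]$, there is a well defined $G_K$-equivariant map
$$\lambda\colon D\longrightarrow B[n],\qquad \lambda(P_0+m)=\ell m\quad\text{for }P_0\in B(F),\ m\in B[n].$$
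Choose $Q,Q_1\in B(\overline K)$ with $nQ=P$ and $nQ_1=tP$. These points are unramified outside $\Sigma'$. For an integer $x\geq0$, both $(s^x-1)t$ and $s^x-1-xt$ are multiples of $t^2$ in $\Z[\Gamma]$. So $gQ_1-Q_1$ and $gQ-Q-xQ_1$ lie in $D$ whenever $x$ represents $\chi(g)$, and we can put
$$u(g)=\lambda(gQ_1-Q_1),\qquad u_1(g)=\lambda(gQ-Q-xQ_1).$$
The second expression does not depend on $x$ because $nQ_1\in B(F)$. The cochain $u$ is a cocycle, and
$$du_1(g,h)=g\,u_1(h)-u_1(gh)+u_1(g)=-\chi(h)\,\lambda(gQ_1-Q_1),$$
that is, $du_1=-u\cup\chi$. On $G_F$, the cochains $u$ and $u_1$ are the Kummer cocycles of $\ell\,tP$ and $\ell P$. As $D_v\subset G_F$ for $v\in S$, Lemma \ref{recip} applies. Restricting its conclusion to $G_F$ gives $\ell^{a_0+1}tP\in nB(F)$.

For $(ii)$, let $G'\subset G_{\Sigma'}$ be the subgroup fixing $F$. The Kummer map embeds $B(F)/\ell B(F)$ equivariantly in $H^1(G',B[\ell])$. We have exact sequences
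$$H^1(G_{\Sigma'},B[\ell])\longrightarrow H^1(G',B[\ell])^\Gamma\longrightarrow H^2(\Gamma,B(F)[\ell]),$$
$$H^1(G_\Sigma,B[\ell])\longrightarrow H^1(G_{\Sigma'},B[\ell])\longrightarrow\Hom(I_\fq,B[\ell]),$$
$$(B(F)/\ell B(F))^\Gamma\longrightarrow(\Omega/\ell\Omega)^\Gamma\longrightarrow H^1(\Gamma,B(F)_{\mathrm{tors}}\otimes\F_\ell).$$
The group $\Gamma$ is cyclic and the maximal pro-$\ell$ quotient of $I_\fq$ is procyclic, so each of the three right hand terms has dimension at most $2b$. Any $d\geq\dim H^1(G_\Sigma,B[\ell])+6b$ is suitable.
\end{proof}

\subsection{The layers in which the rank grows}

We denote by $\varphi$ Euler's function and by $\Phi_m$ the $m$-th cyclotomic polynomial.

\begin{lem}\label{layers}
Assume that $N>ad$. Let $J$ be the set of integers $j$ such that $\varphi(\ell^j)>d$ and some primitive $\ell^j$-th root of unity is an eigenvalue of $s$ on $\Omega\otimes\C$. Then $J$ has at most $ad$ elements.
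\end{lem}

\begin{proof}
Let $M=\Hom(\Omega,\Z_\ell)$, on which the polynomial ring $\Z_\ell[t]$ acts by transposition. The operator $t$ is nilpotent modulo $\ell$, and $M/(\ell,t)M$ is dual to $(\Omega/\ell\Omega)^\Gamma$. By Proposition \ref{lattice} $(ii)$ and Nakayama's lemma, $M$ has generators $m_1,\dots,m_d$ over $\Z_\ell[t]$.

Proposition \ref{lattice} $(i)$ says that on $\Omega/n\Omega$ the kernel of $t^2$ is contained in the kernel of $\ell^at$. By duality $\ell^a\,tM\subset t^2M+nM$. So there are square matrices $Y_1,Y_2$ of size $d$ over $\Z_\ell[t]$ such that $\ell^at\,\mathrm{Id}-t^2Y_1-nY_2$ kills the column $(m_i)$. Its determinant $f\in\Z_\ell[t]$ kills $M$, and
$$f\equiv\ell^{ad}t^d\pmod{(n,t^{d+1})}.$$
As $N>ad$, the coefficient of $t^d$ in $f$ has valuation exactly $ad$.

On the other hand, $f$ is divisible by the minimal polynomial of $t$ on $\Omega\otimes\Q$, hence by the monic polynomial $\prod_{j\in J}\Phi_{\ell^j}(1+t)$. Each factor is congruent to $t^{\varphi(\ell^j)}$ modulo $\ell$, so it lies in the ideal $(\ell,t^{d+1})$. Thus $f\in(\ell^{|J|},t^{d+1})$, and $|J|\leq ad$.
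\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
Let $A_1$ be the Weil restriction of $A$ from the cyclic extension cut out by $\psi$. The representation $A_1(\overline K)\otimes\C$ is the sum of the twists of $A(\overline K)\otimes\C$ by the powers of $\psi$. So if $\theta$ does not occur in $A_1$, then $\psi\theta$ does not occur in $A$. Replacing $A$ by $A_1$, we may assume that $\psi=1$. We enlarge $S$ so that it satisfies the conditions of Section \ref{secheight}, and we use the notation introduced since.

The constants $a$ and $d$ do not depend on $N$. We can therefore choose $N$ so large that more than $ad$ integers $j$ satisfy
$$\max(j_0,3)\leq j\leq N,\qquad\varphi(\ell^j)>d.$$
By Lemma \ref{layers} one of them is not in $J$. For this $j$, let $\chi_j$ be a complex character of $\Gamma$ of order $\ell^j$. It does not occur in $B$. The twist of $A(\overline K)\otimes\C$ by $\eta^{-1}$ is a direct summand of $B(\overline K)\otimes\C$, so $\theta=\eta\chi_j$ does not occur in $A$. This character has order $\ell^j$ since $j\geq3$. It is trivial at $S$ and is ramified exactly at $\fp$ and $\fq$.
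\end{proof}

\section{Existence of extensions violating the Hasse principle}\label{secHP}

By the Lang--Weil estimates and Hensel's lemma, a geometrically integral variety has local points at all but finitely many places. The remaining obstructions can be removed one cyclic step at a time.

\begin{lem}\label{tower}
Let $X$ be a geometrically integral variety over $K$, and let $S_0$ be a finite set of places at which $X$ has local points. There is a tower $K=K_0\subset K_1\subset\dots\subset K_m$, each step cyclic of prime degree, such that $S_0$ splits completely in $K_m$ and $X$ is locally soluble over $K_m$.
\end{lem}

\begin{proof}
For each place $v$ with $X(K_v)=\emptyset$, choose a finite Galois extension of $K_v$ over which $X$ has a point. Its Galois group is solvable, so it is a tower of cyclic extensions of prime degree. We go through these finitely many local steps in turn.

Let $E'/E$ be one of them, of degree $\ell$ and above $v$. Let $K_i$ be the last field constructed, and suppose that $E$ embeds over $K_v$ in $(K_i)_w$ for all $w\mid v$. Each compositum $E'(K_i)_w$ is cyclic of degree $1$ or $\ell$ over $(K_i)_w$. If all these degrees are $1$ there is nothing to do. Otherwise we apply the Grunwald--Wang theorem, which has no exceptional case in prime exponent (\cite{NSW}, 9.2.8). It gives a cyclic extension $K_{i+1}/K_i$ of degree $\ell$, split above $S_0$, with these composita as completions above $v$.
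\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $X$ is locally soluble over $K$ we take $L=K$. Otherwise let $K_i$ be the first field of the tower of Lemma \ref{tower} over which $X$ is locally soluble. We replace $K$ by $K_{i-1}$ and $S_0$ by the set of places above it. We now have a place $v_0$ with $X(K_{v_0})=\emptyset$, and a character $\psi$ of prime order $\ell$ whose field $K_\psi$ is split at $S_0$ and makes $X$ locally soluble.

Let $f\colon X\to Y$ be an unramified morphism to a torsor under an abelian variety $A$. Choose a finite set $S$ containing $S_0$, the archimedean places, the places where $\psi$ ramifies and the places where $X$ has no local point. We take $S$ large enough for $f$ to extend to an unramified morphism $\mathcal X\to\mathcal Y$ over $\cO_S$, where $\mathcal X$ is projective and $\mathcal Y$ is a torsor under an abelian scheme extending $A$.

Let $\theta$ be given by Theorem \ref{twist} with $j_0=2$, and let $\fp,\fq\notin S$ be its ramified places. Let $L/K$ be the cyclic extension of degree $\ell^j$ cut out by $\psi\theta$. Let $L'$ be its subfield with $[L:L']=\ell$, and let $\tau$ generate $\Gal(L/L')$.

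Above $S$, the fields $L$ and $K_\psi$ have the same completions. So $S_0$ splits completely in $L$, and $X$ is locally soluble over $L$. The field $L'$ is cut out by $(\psi\theta)^\ell=\theta^\ell$, so $v_0$ splits completely in $L'$. In particular $X(L')=\emptyset$. It remains to show that every point $x\in X(L)$ is fixed by $\tau$.

The faithful characters of $\Gal(L/K)$ are the Galois conjugates of $\psi\theta$. As $A(L)\otimes\Q$ is a rational representation, none of them occurs in $A$. This means that $\tau$ acts trivially on $A(L)\otimes\Q$. The point
$$y=f(\tau x)-f(x)\in A(L)$$
satisfies $y+\tau y+\dots+\tau^{\ell-1}y=0$. It is therefore a torsion point.

The character $\psi\theta$ is ramified at $\fp$ and at $\fq$. The two inertia groups are nontrivial subgroups of the cyclic $\ell$-group $\Gal(L/K)$, so both contain $\tau$. Extend $x$ and $\tau x$ to points of $\mathcal X$ over the ring $\cO_{L,S}$ of $S$-integers of $L$. They have the same reduction at the places above $\fp$ and $\fq$, so $y$ reduces to zero at these places. The order of a torsion point in the kernel of reduction is a power of the residue characteristic. The residue characteristics of $\fp$ and $\fq$ being distinct, we get $y=0$.

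The points $x$ and $\tau x$ of $\mathcal X(\cO_{L,S})$ thus have the same image in $\mathcal Y$, and they agree at a closed point. The diagonal of the separated unramified morphism $\mathcal X\to\mathcal Y$ is open and closed, so $x=\tau x$. Hence $X(L)=X(L')=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
A curve $C$ of positive genus embeds in $\operatorname{Pic}^1_C$, which is a torsor under its Jacobian. So $(i)$ follows from Theorem \ref{main} and the Hasse--Minkowski theorem. For $(iii)$ we apply Theorem \ref{main} to the torsor representing the given class.

For $(ii)$, note that a field $L$ over which $C$ violates the Hasse principle is different from $K$. It is then enough to find such a field linearly disjoint from a given finite Galois extension $M/K$. Choose a finite set $S_0$ of places where $C$ has local points, unramified in $M$, whose Frobenius classes cover $\Gal(M/K)$. Let $L$ be given by Theorem \ref{main}. The places of $S_0$ split completely in $L\cap M$, so $L\cap M=K$.
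\end{proof}

\begin{rem}
In Theorem \ref{main} it would not be enough to ask for a nonconstant morphism to a torsor. The product of a conic without rational points and an abelian variety has no rational point, yet it satisfies the Hasse principle over every finite extension.
\end{rem}

\end{document}
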